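\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\title{On $p$-adic groups as Galois groups of transcendental extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $F$ be an algebraically closed extension of $\C$ of finite
transcendence degree, and let $G=\Aut(F/\C)$. In search of an algebraic
theory of uniformization, Piatetski-Shapiro and Shafarevich \cite{pss}
made $G$ into a locally compact group and extended the Galois
correspondence to it. In transcendence degree one, Rovinsky \cite{ro}
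showed that the automorphisms of this topological group come from $F$.
The main examples in \cite{pss} are the fields of automorphic functions
of growing level, on which $p$-adic groups act by Hecke correspondences.

It is natural to ask whether $p$-adic groups can act in any other way.
Ihara \cite{ih} treated ${\rm PSL}_2$ over a $p$-adic field, acting on a
tower of curves of genus $>1$ with finitely many branch points. He matched
such towers with lattices, which are arithmetic by the work of
Margulis \cite{ma}. In higher dimension, the case of an \'etale tower
over a projective manifold with ample canonical class is covered by the
theorems of Nadel \cite{na} and Frankel \cite{fr}, together with \cite{ma}.

We answer the question for all isotropic simple $p$-adic groups $H$, in
all dimensions. {\it If $H$ acts non-trivially on a tower of complex
varieties $X_U$, indexed by its compact open subgroups, then the tower is
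birationally and equivariantly the pull-back of the tower of a connected
Shimura variety.} Nothing is assumed about ramification, singularities,
properness or Kodaira dimension. The same holds for birational actions
with finitely many branch divisors. The exact statement is
Theorem \ref{main}. It follows that groups of types $G_2$, $F_4$, $E_8$
never act, and for every other group we find the least dimension in which
it does (Corollary \ref{list}).

The plan of passing to a Lie group and then to a harmonic map is that of
\cite{na,fr}; see also Kazhdan \cite{ka}. Here there is no
K\"ahler--Einstein metric to start with, and at first not even a local
system. We obtain the local system in \S\ref{s2}. In \S\ref{s3} a theorem
of Cadorel, Deng and Yamanoi \cite{cdy} leads to an invariant volume form,
and in \S\ref{s4} this form turns the birational action into an isometric
one.

\subsection{Notations} We fix a finite extension $E$ of $\Q_p$ and an
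adjoint, absolutely simple, isotropic group ${\bf H}$ over $E$. Let
$H={\bf H}(E)^+$ be the subgroup generated by the unipotent elements. It is
open of finite index in ${\bf H}(E)$, non-compact, and simple \cite{ti}.

We regard its Lie algebra ${\mathfrak h}$ as a simple Lie algebra over
$\Q_p$, and $H$ as a subgroup of ${\rm GL}({\mathfrak h})$. We fix a
lattice ${\mathfrak u}\subset{\mathfrak h}$ so small that the exponential
series maps it bijectively onto a torsion-free compact open subgroup
$U\subset H$, and maps $p{\mathfrak u}$ onto an open normal subgroup
$U_1\subset U$.

Varieties are irreducible and defined over $\C$. The unit disc is $\DD$,
and $\cG^0$ is the identity component of a Lie group $\cG$.

\section{$H$-fields and their ramification} \label{s2}
An {\sl $H$-field} is an extension $\Omega$ of $\C$ with a non-trivial
action of $H$ over $\C$, such that every element has an open stabilizer and
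$L=\Omega^U$ is finitely generated over $\C$. The action is faithful, and
$\Omega/L$ is Galois with group $U$. Thus the $H$-fields with algebraic
closure $F$ correspond to the presentations of $H$ as the quotient of an
open subgroup of $G$ by a compact normal subgroup.

We call $\Omega$
\begin{itemize}
\item {\sl regular}, if $L$ has a model $X$ such that $H$ acts by
automorphisms on the normalization $\widehat X$ of $X$ in $\Omega$;
\item {\sl almost unramified}, if $\Omega/L$ is unramified over some
smooth quasi-projective model of $L$.
\end{itemize}
The first condition is what we mean by an action on a tower of varieties.
In transcendence degree one it always holds: take for $X$ the smooth
projective model.

Here are the standard examples. Let $T$ be a totally real number field,
${\bf G}$ an adjoint absolutely simple group over $T$, and ${\mathfrak p}$
a place with $(T_{\mathfrak p},{\bf G}_{T_{\mathfrak p}})\cong(E,{\bf H})$.
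Suppose that the symmetric space $D$ of ${\bf G}(T\otimes{\mathbb R})$ is
Hermitian of positive dimension. Let $\Delta\subset{\bf G}(T)\cap H$ be a
$\{{\mathfrak p}\}$-arithmetic group which is dense in $H$ and acts
holomorphically on $D$. Put
$$\Omega_\Delta=\bigcup_{U'}\C\bigl((\Delta\cap U')\backslash D\bigr),$$
where $U'$ runs over the open subgroups of $U$. The action of $\Delta$ on
$\Omega_\Delta$ extends by continuity to $H$. We obtain an almost unramified
regular $H$-field, which we call a {\sl Shimura $H$-field}.

\begin{prop} \label{ram} A regular $H$-field is almost unramified.
\end{prop}
{\it Proof.} We may suppose $X$ normal. By purity of the branch locus, it
suffices to show that a prime divisor of $X$ ramified in $\Omega$ is already
ramified in the finite extension $\Omega^{U_1}$.

Let $v$ be a point of $\widehat X$ over such a divisor. Let $H_v$ be its
stabilizer, and $I\subset H_v$ the subgroup acting trivially on its residue
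field. For $h\in H$ the group $I\cap hUh^{-1}$ is the inertia group of a
discrete valuation of residue characteristic zero, so it is procyclic.
These groups are torsion-free, pro-$p$ and pairwise commensurable. Hence
$I\cap hUh^{-1}=\exp\Lambda_h$, where the $\Lambda_h$ are lattices in one
line $\ell\subset{\mathfrak h}$. If $\Lambda=\bigcup_h\Lambda_h$, then
$$\Lambda_h=\Lambda\cap\Ad(h){\mathfrak u}.$$

Call the coset $hU$ {\sl shallow} if
$\Lambda_h\not\subset p\Ad(h){\mathfrak u}$. This means that the prime
divisor of $X$ under $h^{-1}v$ is ramified in $\Omega^{U_1}$. That divisor
determines the double coset $H_vhU$. Therefore $H_v$ has finitely many orbits
on the shallow cosets.

Suppose that $\Lambda\neq\ell$, so that $\Lambda=\Z_p\xi$. Since $H_v$
preserves $\Lambda$, the function
$$j(hU)=\min\{j\in\Z:\ p^j\xi\in\Ad(h){\mathfrak u}\}$$
is $H_v$-invariant. It is not bounded above, since the orbit of $\xi$ spans
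${\mathfrak h}$ and $H$ is unbounded. But every coset with $j(hU)\ge 0$ is
shallow, a contradiction. So $\Lambda=\ell$, and every coset, in particular
$U$, is shallow. \hfill $\Box$

\section{An invariant volume form} \label{s3}
Let $\Omega$ be an $H$-field, unramified over a smooth quasi-projective model
$X$ of $L$. It defines a homomorphism $\rho:\pi_1(X(\C))\longrightarrow U$.
The image $\Gamma$ is dense in $U$, and so Zariski dense in ${\bf H}$.

The {\sl monodromy} of a subvariety is the image under $\rho$ of the
fundamental group of its normalization. One says that $\rho$ is {\sl big}
if every subvariety of positive dimension through a very general point has
infinite monodromy.

\begin{lemma} \label{big} There is an almost unramified $H$-subfield
$\Omega_1\subset\Omega$, algebraically closed in $\Omega$, whose
representation $\rho$ is big. \end{lemma}
{\it Proof.} By Koll\'ar \cite[Theorem 4.1]{ko}, there is a dominant rational
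map $X\dashrightarrow X_1$, with irreducible general fibre, which contracts a
subvariety through a very general point exactly when its monodromy is finite.
Let $\Omega_1$ be the algebraic closure of $\C(X_1)$ in $\Omega$.

Finiteness of monodromy is not affected by shrinking $X$ or by passing to a
finite \'etale cover. So $\Omega_1$ depends neither on the model nor on the
choice of an open subgroup of $U$. Hence it is $H$-stable, and
$\Omega_1^U=\C(X_1)$.

After shrinking, $X\longrightarrow X_1$ is a topological fibre bundle over
a smooth base. Its fibres have trivial monodromy, as $U$ is torsion-free.
Thus $\rho$ factors through $\pi_1(X_1)$, and $\Omega_1$ is the
corresponding unramified extension. If a subvariety of $X_1$ has finite
monodromy, then so has its preimage in $X$. This gives bigness.
\hfill $\Box$

\vspace{4mm}
{\it Up to Theorem \ref{main} we suppose that $\rho$ is big}, and we put
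$n=\dim X$.

The space $\widehat X(\C)$ is a flat principal $U$-bundle over $X(\C)$.
We call its path components {\sl leaves}. They are permuted transitively
by $U$. Fix the leaf $\tX$ with stabilizer $\Gamma$. It is a connected
Galois covering of $X$ with group $\Gamma$, and the elements of $\Omega$ are
meromorphic functions on it.

An element $h\in H$ identifies dense Zariski open subsets of two finite
covers of $X$, together with their preimages in $\widehat X$. A leaf stays
connected when a proper analytic subset is removed, so $H$ acts on the set
of leaves. Let $\Delta\subset H$ be the stabilizer of $\tX$. Then
\begin{equation} \label{delta}
\Delta\cap U=\Gamma,\qquad \Delta U=H.
\end{equation}
Each $\delta\in\Delta$ acts as a biholomorphism between the complements of
two proper analytic subsets of $\tX$, and it covers a birational map between
finite covers of $X$. The group $\Delta$ is countable and dense in $H$.
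As $H$ is simple,
\begin{equation} \label{normal}
\mbox{every non-trivial normal subgroup of $\Delta$ is dense in $H$.}
\end{equation}

The next construction is a variant of the Kobayashi--Eisenman volume and of
its meromorphic version due to Yau \cite{ya}.

\begin{prop} \label{vol} After shrinking $X$, there are an integer $m\ge1$
and an upper semicontinuous volume form $\mu$ on $\tX$ such that
\begin{enumerate}
\item $\delta^*\mu=\mu$ for each $\delta\in\Delta$, on the open set where
$\delta$ acts as above;
\item $\int_X\mu<\infty$;
\item there is a finite-dimensional space $W$ of algebraic $m$-canonical
forms which embeds $X$ in a projective space, and $|s|^{2/m}/\mu$ is bounded
for each $s\in W$.
\end{enumerate} \end{prop}
{\it Proof.} A {\sl test map} is a holomorphic map
$\varphi:\DD^n-Z\longrightarrow\tX$, where $Z$ is an analytic subset missing
$0$, such that $\varphi$ is a local isomorphism at $0$ and $\varphi^*a$ is
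meromorphic on $\DD^n$ for all $a\in\Omega$. Let $P$ be the Poincar\'e volume
form of $\DD^n$, and put
$$\mu(x)=\inf\{\varphi_*P(0):\ \mbox{$\varphi$ is a test map},\
\varphi(0)=x\}.$$
This form satisfies (1), and shrinking $X$ only restricts it. Composing
$\varphi$ with automorphisms of $\DD^n$ close to the identity shows that it
is upper semicontinuous.

Let $\overline X$ be a smooth projective compactification whose boundary
$\bigcup Y_i$ has simple normal crossings. The universal covering of a chart
$(\DD^*)^a\times\DD^{n-a}\subset X$ provides test maps. So $\mu$ is bounded
by the Poincar\'e volume form of the chart, and (2) follows.

For (3) we first adjust $\overline X$. The local monodromies $\gamma_i$ of
the components $Y_i$ through a given point commute, and define a homomorphism
$\Z^r\longrightarrow U$ with saturated kernel. Choose a regular projective
subdivision of the cone complex of the boundary in which the intersection of
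each cone with the span of this kernel is a union of cones. After the
corresponding toroidal modification, at every point we have
\begin{equation} \label{tor}
\mbox{if $\textstyle\prod\gamma_i^{m_i}=1$ and all $m_i\ge0$, then
$m_i=0$ whenever $\gamma_i\ne1$.}
\end{equation}
Let $Y$ be the union of the $Y_i$ with $\gamma_i\neq1$. Then $\rho$ extends
to $\overline X-Y$.

By \cite[Theorem A]{cdy}, a smooth quasi-projective variety with a big
Zariski dense representation of its fundamental group in a complex semisimple
group is of logarithmic general type. Embedding $E$ in $\C$, we conclude that
$K_{\overline X}+Y$ is big. Choose a divisor $A$ with $A$ and $A-Y$ very
ample, an integer $m\ge1$, and a non-zero section $s_0$ of
$m(K_{\overline X}+Y)-A$. Let $t_j$ be a basis of $H^0(A)$, and let
$\sigma_i$ be the sections defining the components of $Y$. On
$\overline X-Y$ put
$$\Psi=\Bigl(\sum_j|s_0t_j|^2\Bigr)^{1/m}
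\prod_i\bigl(\log\|\sigma_i\|^2\bigr)^{-2}.$$
This is the volume form of Carlson--Griffiths \cite{cg} and Sakai \cite{sa}.
If the Hermitian norms $\|\sigma_i\|$ are scaled to be small enough, then
$dd^c\log\Psi$ dominates a metric of Poincar\'e type along $Y$. In
particular $\log\Psi$ is plurisubharmonic, and
$(dd^c\log\Psi)^n\ge c\Psi$ where $s_0\neq0$, for a constant $c>0$.

We claim that $\Psi\le C\mu$ for a constant $C$. A test map $\varphi$
induces a meromorphic map $\DD^n\dashrightarrow\overline X$, which is
holomorphic outside an analytic set $Z'$ of codimension $\ge2$. As $\varphi$
takes values in $\tX$, the monodromy around every divisor of $\DD^n$ is
trivial. By (\ref{tor}), the image of $\DD^n-Z'$ misses $Y$. So
$\log\varphi^*\Psi$ is plurisubharmonic on $\DD^n-Z'$, and hence locally
bounded above on $\DD^n$.

Take a holomorphic function $g$ vanishing on $Z'$, with $g(0)\ne0$. Let
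$P_r$ be the Poincar\'e volume form of the polydisc of radius $r<1$. For
$\varepsilon>0$ the function
$$\log(\varphi^*\Psi/P_r)+\varepsilon\log|g|$$
attains its maximum at an interior point where $g$ and $\varphi^*\Psi$ do
not vanish. At that point $\varphi^*dd^c\log\Psi\le dd^c\log P_r$. Taking
$n$-th powers gives $\varphi^*\Psi\le CP_r$ there, with $C$ depending only on
$c$ and $n$. Letting $\varepsilon\to0$ and then $r\to1$, we get the claim.

Finally, put $W=s_0\prod_i\sigma_i\cdot H^0(A-Y)$ and remove from $X$ the
zeros of $s_0$. For $s\in W$ the ratio $|s|^{2/m}/\Psi$ is bounded.
\hfill $\Box$

\section{The real completion of $\Delta$} \label{s4}
\begin{lemma} \label{man} The manifold $\tX$ is an open subset, with
complement of measure zero, of a connected complex manifold $M$ with a
continuous Finsler metric, on which $\Delta$ acts faithfully by holomorphic
isometries. \end{lemma}
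{\it Proof.} Let $B$ be the Banach space of holomorphic $m$-canonical forms
on $\tX$ with finite norm $\sup|s|/\mu^{m/2}$. As $\mu$ is upper
semicontinuous, a form of finite norm given outside a proper analytic subset
extends to $\tX$ with the same norm. So $\Delta$ acts on $B$ by linear
isometries.

Evaluation gives an equivariant holomorphic map $\Phi$ from $\tX$ to the space
${\mathbb P}(B^*)$ of lines in $B^*$. It is an immersion, because
$W\subset B$. The tangent space to ${\mathbb P}(B^*)$ at a line $\lambda$ is
${\rm Hom}(\lambda,B^*/\lambda)$, and the operator norm defines a
$\Delta$-invariant Finsler metric.

Let $M$ be the set of germs of $n$-dimensional submanifolds of
${\mathbb P}(B^*)$ of the form $\delta\Phi(\tX,x)$, where $\delta\in\Delta$
and $x\in\tX$. With the obvious charts, $M$ is a complex manifold immersed in
${\mathbb P}(B^*)$, and it is Hausdorff by the identity theorem. It inherits
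the metric and the action of $\Delta$. The natural map
$\tX\longrightarrow M$ is a local isomorphism. Its image is dense and of full
measure in each chart, so $M$ is connected.

An element of $\Delta$ acting trivially on $M$ fixes the ratios of the forms
in $W$. These generate $L$, so the element lies in $U$. By (\ref{normal}),
the action on $M$ is faithful.

Suppose that $x,x'\in\tX$ give the same germ. Projecting to
${\mathbb P}(W^*)$, we see that $x'=\gamma x$ with $\gamma\in\Gamma$, and that
$\Phi\circ\gamma=\Phi$ near $x$, hence everywhere. So $\gamma$ acts trivially
on $M$, and $x=x'$. \hfill $\Box$

\vspace{4mm}
The isometry group of a connected locally compact metric space is locally
compact and acts properly, by the theorem of van Dantzig and van der Waerden.
Let $\cG$ be the closure of $\Delta$ in the isometry group of $M$. It consists
of holomorphic maps, so it is a Lie group acting smoothly on $M$ \cite{bm}.

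Let $S$ be the adjoint group of the largest semisimple quotient of $\cG^0$
without compact factors. Conjugation defines a homomorphism
$\pi:\cG\longrightarrow\Aut(S)$, and $\pi(\cG^0)=S$.

\begin{prop} \label{lat} The group $S$ is non-trivial, $\pi$ is injective on
$\Delta$, and $\pi(\Gamma)$ is a lattice in $\Aut(S)$. The group
$\Delta_1=\Delta\cap\pi^{-1}(S)$ is an irreducible lattice in $S\times H$.
\end{prop}
{\it Proof.} The group $\Gamma$ is discrete in $\cG$, since it acts properly
discontinuously on $\tX$. The form $\mu$ defines a non-zero Radon measure on
$M$, invariant under $\Delta$ and hence under $\cG$. Disintegrate it into
invariant measures on the $\cG$-orbits. By Proposition \ref{vol} (2), almost
every orbit has finite volume modulo $\Gamma$. The stabilizers are compact,
so $\Gamma$ is a lattice in $\cG$.

By (\ref{delta}), $\Gamma$ has infinite index in $\Delta$, so $\cG$ is not
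discrete. Hence $\Delta\cap\cG^0$ is non-trivial, and by (\ref{normal}) it is
dense in $H$. So the lattice $\Gamma_0=\Gamma\cap\cG^0$ of $\cG^0$ is dense
in $U$.

The image of a lattice of a connected Lie group in $S$ is again a lattice.
This is the theorem of Auslander and Wang (see \cite{ge}), combined with
\cite[Corollary 5.17]{ra} for the centre. So $\pi(\Gamma_0)$ is a lattice in
$S$. The kernel of $\pi$ on $\cG^0$ is amenable. Its intersection with
$\Gamma$ is thus an amenable linear group, which is virtually solvable by the
Tits alternative. It is also normal in the Zariski dense subgroup $\Gamma$ of
${\bf H}$, so it is trivial. In particular $S\neq1$.

It follows that $\Gamma\cap\ker\pi$ commutes with $\Gamma_0$, and hence is
trivial. Then $\Delta\cap\ker\pi$ meets $U$ trivially, and so is trivial by
(\ref{normal}). The group $\pi(\Gamma)$ normalizes the lattice
$\pi(\Gamma_0)$, so by Borel's density theorem it is a lattice in $\Aut(S)$.

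Now (\ref{delta}) shows that $\Delta$ is a lattice in $\Aut(S)\times H$. If
$\Delta_1$ were reducible, it would contain two commuting infinite normal
subgroups. As $\Delta_1$ is dense in the simple group $H$, both would be
dense in $H$, which is absurd. \hfill $\Box$

\section{Uniformization of $H$-fields}
Let $D$ be the symmetric space of $S$, and ${\mathfrak s}$ the Lie algebra
of $S$.

We use the following theorem of T.~Mochizuki
\cite[Theorem 25.28 and Lemma 25.29]{mo}. A semisimple local system on a
smooth quasi-projective variety has a tame, purely imaginary, pluriharmonic
metric. On a simple local system this metric is unique up to a constant
factor, and in general it is an orthogonal sum of such metrics on simple
summands. This class of metrics is stable under tensor operations and under
pull-back by algebraic morphisms. In particular, flat tensors are annihilated
by the Higgs field $\theta$ and by its adjoint.

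\begin{lemma} \label{hol} The space $D$ is Hermitian, and for one of its
invariant complex structures there is a $\cG$-equivariant holomorphic
submersion $f:M\longrightarrow D$. \end{lemma}
{\it Proof.} On the finite cover of $X$ with group $\Gamma\cap\Delta_1$, and on
all its finite covers, the simple ideals of ${\mathfrak s}_\C$ give pairwise
non-isomorphic simple local systems. Normalize their metrics to have the same
volume as the Killing form. The result is a map $f$ from $\tX$ to the space of
Hermitian metrics on ${\mathfrak s}_\C$.

By uniqueness, these metrics are invariant under complex conjugation. Each
$\delta\in\Delta$ covers an algebraic isomorphism between Zariski open subsets
of finite covers of $X$, so uniqueness also gives
$f\circ\delta=\pi(\delta)\circ f$. Hence $f$ extends to
$M=\bigcup\delta\tX$, and by continuity it is $\cG$-equivariant.

The Lie bracket is a flat tensor. So $df$, which is a multiple of
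$\theta+\theta^*$, takes values in the derivations of ${\mathfrak s}$, that
is, in ${\rm ad}\,{\mathfrak s}$. Therefore $f(M)$ is a single $S$-orbit, and
by equivariance $f$ is a submersion onto it. Again by equivariance, the
self-adjoint part of each element of ${\rm ad}\,{\mathfrak s}$ is a value of
$df$. So each metric $f(x)$ defines a Cartan decomposition
${\mathfrak s}={\mathfrak k}\oplus{\mathfrak m}$, and the orbit is $D$.

The rest follows an argument of Sampson and of Carlson and Toledo \cite{ct}.
As $\theta\wedge\theta=0$, the subspace
$V_x=\theta(T^{1,0}_xM)\subset{\mathfrak m}_\C$ is abelian. As $f$ is a
submersion, $V_x+\overline{V}_x={\mathfrak m}_\C$. The intersection
$V_x\cap\overline{V}_x$ commutes with ${\mathfrak m}_\C$, which generates
${\mathfrak s}_\C$, so it is zero. Hence $\ker df$ is the holomorphic
subbundle $\ker\theta$, and the connected components of the fibres of $f$ are
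the leaves of a holomorphic foliation.

The map $f$ identifies the local leaf spaces of this foliation with open
subsets of $D$, and $V_x$ is their holomorphic tangent space. So $V_x$ is
constant on the component of the fibre through $x$. The identity component of
the stabilizer of $f(x)$ in $\cG$ preserves this component, and it maps onto
the isotropy group of $f(x)$ in $S$. Thus $V_x$ is invariant under the
isotropy group, and defines an invariant complex structure on $D$. There are
only finitely many of these and $M$ is connected, so the structure does not
depend on $x$. \hfill $\Box$

\begin{theorem} \label{main} Let $\Omega$ be an $H$-field. Consider the
conditions
\begin{enumerate}
\item $\Omega$ is regular;
\item $\Omega$ is almost unramified;
\item $\Omega$ contains a Shimura $H$-field $\Omega_\Delta$ as an $H$-stable
subfield.
\end{enumerate}
Then {\rm (1)} implies {\rm (2)}, and {\rm (2)} is equivalent to {\rm (3)}.
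When {\rm (3)} holds, $\Omega$ is the compositum of $\Omega_\Delta$ and
$\Omega^U$, and $\Omega_\Delta$ can be chosen algebraically closed in
$\Omega$. \end{theorem}
{\it Proof.} The first implication is Proposition \ref{ram}. If (3) holds,
then $U$ acts faithfully on $\Omega_\Delta$, so
$\Omega=\Omega_\Delta\Omega^U$ by Galois theory. This gives (2).

Suppose that (2) holds. By Lemma \ref{big}, it suffices to show that $\Omega$
is itself a Shimura $H$-field when $\rho$ is big.

By Proposition \ref{lat}, $\Delta_1$ is an irreducible lattice in the group
$S\times H$, whose total rank is at least two. Margulis' arithmeticity theorem
\cite[Chapter IX]{ma} provides a number field $T$, an adjoint absolutely
simple $T$-group ${\bf G}$ and a finite place ${\mathfrak p}$ such that
\begin{itemize}
\item $(T_{\mathfrak p},{\bf G}_{T_{\mathfrak p}})\cong(E,{\bf H})$;
\item $S$ is the product of the non-compact factors of
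${\bf G}(T\otimes{\mathbb R})^0$;
\item under these identifications $\Delta_1$ is commensurable with a
$\{{\mathfrak p}\}$-arithmetic subgroup of ${\bf G}(T)$.
\end{itemize}
The elements of $\Delta$ commensurate a Zariski dense subgroup of
${\bf G}(T)$, and ${\bf G}$ is adjoint, so $\Delta\subset{\bf G}(T)$. The
natural map $\Delta\longrightarrow\Aut(S)$ equals $\pi$, since the two agree
on a normal subgroup of finite index whose image has trivial centralizer.

By Lemma \ref{hol}, $D$ is Hermitian and $\Delta$ acts on it holomorphically.
In particular $S$ has no complex factor, so $T$ is totally real. Thus the
Shimura $H$-field $\Omega_\Delta$ is defined.

By Borel's extension theorem \cite{bo}, the holomorphic map
$X\longrightarrow\Gamma\backslash D$ induced by $f$ is algebraic. It is
dominant and its fibres have trivial monodromy. As $\rho$ is big,
$\dim D=n$. The orbits of $\cG^0$ in $M$ map onto $D$, so they are open, and
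$M$ is a single orbit. Hence $f$ is a covering map. Since $D$ is simply
connected, $f$ is an isomorphism.

For each open subgroup $U'\subset U$ the map
$(\Delta\cap U')\backslash\tX\longrightarrow(\Delta\cap U')\backslash D$
is therefore algebraic, dominant and injective, and so birational. Thus $f^*$
is an isomorphism $\Omega_\Delta\stackrel{\sim}{\longrightarrow}\Omega$. It
commutes with $\Delta$, and hence with $H$. \hfill $\Box$

\begin{cor} \label{list} An almost unramified (respectively, regular)
$H$-field exists if and only if the absolute type of ${\bf H}$ is not $G_2$,
$F_4$ or $E_8$. Its least possible transcendence degree over $\C$ is
$$\begin{array}{c|c|c|c|c|c}
A_r & B_r & C_r & D_r\ (r\ge4) & E_6 & E_7\\ \hline
r & 2r-1 & r(r+1)/2 & 2r-2 & 16 & 27
\end{array}$$
and every such field of this transcendence degree is a Shimura $H$-field.
In particular, every $H$-field of transcendence degree one is the field of a
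tower of Shimura curves, and then $H={\rm PSL}_2(E)$. \end{cor}
{\it Proof.} The three excluded types have no Hermitian real form. For the
other types, the table gives the least dimension of a Hermitian symmetric
domain. Theorem \ref{main} therefore gives the non-existence and the lower
bound. If the bound is attained, then $\Omega$ is algebraic over
$\Omega_\Delta$, and so equal to it.

Conversely, choose a totally real field $T$ with a completion
$T_{\mathfrak p}\cong E$. By Borel and Harder \cite[Theorem B]{bh}, forms of a
given type may be prescribed at finitely many places. So there is a group
${\bf G}$ over $T$ which is ${\bf H}$ at ${\mathfrak p}$, is the required
Hermitian form at one real place, and is compact at the other real places.
Let $\Delta$ be the image of a $\{{\mathfrak p}\}$-arithmetic subgroup of its
simply connected cover. It is a dense subgroup of $H$ by strong
approximation, and $\Omega_\Delta$ has the stated transcendence degree.
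\hfill $\Box$

\vspace{4mm}
{\sc Remark.} We do not know whether every $H$-field of transcendence degree
$\ge2$ is almost unramified. The proof of Proposition \ref{ram} uses that the
translates of a divisor are divisors on one model, and a birational action
may contract them.

\end{document}
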